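\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Diff}{\mathop{\rm Diff}\nolimits}
\newcommand{\Bir}{\mathop{\rm Bir}\nolimits}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Actions of Thompson's group in finite dimensions]{Non-existence of birational, analytic and conservative actions of Thompson's group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Thompson's group $F$ does not embed in the group of birational transformations of a variety, in any dimension and over any field. We also show that it has no faithful action on a compact manifold of any dimension by real-analytic diffeomorphisms, or by volume-preserving bi-Lipschitz homeomorphisms. All three results come from one lemma, which uses commutators to isolate a single copy of a group among many commuting copies. Along the way we prove that a Cremona group contains no wreath product $A\wr\mathbb{Z}$ with $A$ non-abelian, and that in a $C^1$ action of $F$ on a compact manifold only boundedly many subgroups supported on disjoint intervals can move the same point.
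\end{abstract}

\maketitle

\section{Introduction}

\textit{Thompson's group} $F$ consists of the increasing piecewise linear homeomorphisms of $[0,1]$ with dyadic breakpoints and slopes in $2^{\mathbb{Z}}$. It is finitely presented and torsion-free. In 1987, Ghys and Sergiescu \cite{GS} showed that it acts faithfully by $C^\infty$ diffeomorphisms of the circle. It follows that $F$ acts faithfully and smoothly on every manifold of positive dimension. We are concerned here with whether a large enough dimension also allows $F$ to act algebraically, analytically, or preserving a volume.

\medskip

The algebraic question is a case of Cantat's problem of deciding which finitely generated groups embed in the \textit{Cremona groups} $\Bir(\mathbb{P}^d_k)$. For complex surfaces, $F$ is excluded by Cantat's Tits alternative \cite{Ca}. Groups of regular automorphisms are also excluded, by the residual finiteness theorem of Bass and Lubotzky \cite{BL}. For birational maps in dimension at least three, the obstructions known to us come from the word problem (Cornulier \cite{Co}), from finite subgroups (Prokhorov and Shramov \cite{PS}, with Birkar \cite{Bi}), and from spectral gap properties such as property (T) (Cantat and Xie \cite{CX}). None of them applies to $F$.

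\medskip

The other two questions belong to the Zimmer program. In dimension one, the $C^1$ actions of $F$ are well understood by work of Brum, Matte Bon, Rivas and Triestino \cite{BMRT}. In higher dimensions, the main obstructions use distorted elements \cite{P,FH}, fixed point properties \cite{FS}, or higher rank lattices \cite{BFH,EN}. But $F$ has no distorted cyclic subgroups, and it acts properly on a Hilbert space \cite{Fa}. As far as we know, each of the three questions was open in dimension at least three. Our main result answers them in all dimensions.

\begin{thm}\label{thm:main}
Every homomorphism from $F$ to one of the following groups has abelian image:
\begin{enumerate}
\item[(i)] the group $\Bir(X)$, where $X$ is a geometrically integral variety over any field;
\item[(ii)] the group $\Diff^\omega(N)$, where $N$ is a compact connected real-analytic manifold;
\item[(iii)] the group of volume-preserving bi-Lipschitz homeomorphisms of a compact connected Riemannian manifold.
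\end{enumerate}
\end{thm}

Part (iii) covers in particular symplectic diffeomorphisms and volume-preserving piecewise linear maps. Compactness is needed in (ii) and (iii), since $F$ is the deck group of a covering of a closed surface of genus two. By (ii), finitely presented subgroups distinguish smooth from analytic diffeomorphism groups in every dimension. This is the analogue, for these two regularities, of a question of Kim and Koberda \cite{KK}.

\medskip

Our method comes from the construction by Akhmedov and Cohen \cite{AC} of a finitely generated dense subgroup of $\Diff^1_+([0,1])$. They store small copies of prescribed maps along disjoint intervals, erase the unwanted copies with a commutator, and magnify the one that remains. We apply these operations to an unknown action. Storing copies along $K$ intervals produces exponentially many words, and a space of finite dimension has no room to separate their effects on a point. So many of them nearly fix a common point. The following lemma then erases all the copies but one.

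\medskip

Let $A$ be a group with a finite generating set $E\ni 1$ of size $m\geq2$. Let $\iota_1,\dots,\iota_K$ be homomorphisms from $A$ to a group $\Gamma$ whose images commute with one another. For $\eps\in E^K$ put
$$\gamma_\eps=\iota_1(\eps_1)\cdots\iota_K(\eps_K).$$

\begin{lem}\label{lem:erase}
Let $0<\theta\leq 1/2$, and let $D\subseteq E^K$ satisfy $|D|>2m^K(1-1/m)^{\theta K}$. Then there are $\eps\in D$ and more than $(1-2\theta)K$ indices $i$ with the following property. For every $z\in[A,A]$, the element $\iota_i(z)$ is a product of at most $\ell(z)$ elements $(\gamma_{\eps'}\gamma_\eps^{-1})^{\pm1}$ with $\eps'\in D$. The number $\ell(z)$ depends only on $z$ and $E$.
\end{lem}

For birational maps the lemma gives a restriction on all finitely generated groups.

\begin{thm}\label{thm:bir}
Let $X$ be a geometrically integral variety over a field. Let $A\leq\Gamma\leq\Bir(X)$ be finitely generated groups with $A$ non-abelian, and fix a word length on $\Gamma$. There is a constant $C$ with the following property. If $\kappa_1,\dots,\kappa_K\in\Gamma$ have length at most $L$, where $L\geq2$, and the groups $\kappa_iA\kappa_i^{-1}$ commute with one another, then $K\leq C\log L$.
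\end{thm}

\begin{cor}\label{cor:wreath}
Let $A\leq\Bir(X)$ and $t\in\Bir(X)$. If $A$ commutes with $t^iAt^{-i}$ for all $i\geq1$, then $A$ is abelian. In particular, $A\wr\mathbb{Z}$ embeds in no Cremona group when $A$ is non-abelian.
\end{cor}

\begin{proof}
Otherwise we may replace $A$ by a non-abelian subgroup on two generators. Theorem \ref{thm:bir}, applied to $\Gamma=\langle A,t\rangle$ and $\kappa_i=t^i$, gives $K\leq C\log K$ for all $K\geq2$, which is false.
\end{proof}

The hypothesis on $A$ cannot be dropped, since $\mathbb{Z}\wr\mathbb{Z}$ is a group of affine maps of $\mathbb{C}$.

\begin{question}
Can the bound in Theorem \ref{thm:bir} be taken independent of $L$?
\end{question}

The second half of the paper deals with compact manifolds. By a \textit{dyadic interval} we mean a closed interval $I\subset(0,1)$ with distinct dyadic rational endpoints. We write $F_I$ for the subgroup of elements supported in $I$. Part (ii) of Theorem \ref{thm:main} is a consequence of the next result.

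\begin{thm}\label{thm:mult}
Let $F$ act by $C^1$ diffeomorphisms on a compact connected manifold $N$. There is an integer $K$ such that, for any $K$ pairwise disjoint dyadic intervals, every point of $N$ is fixed by the group $F_I$ of at least one of them.
\end{thm}

The diagonal action on the torus $\mathbb{T}^n$ shows that $K$ must grow with the dimension. The theorem fails for bi-Lipschitz actions. Indeed, $F$ is left-orderable, so it acts on an interval with a free orbit, and that action is conjugate to a bi-Lipschitz one \cite{DKN}.

\begin{question}
Can one always take $K=\dim N+1$ in Theorem \ref{thm:mult}?
\end{question}

Several other ingredients are borrowed. The finite models in Section 2 are those used by Cornulier \cite{Co} to prove that Cremona groups are sofic. Slofstra \cite{S} used commuting conjugates of a non-commuting pair to force approximate unitary representations to be large. Le Boudec and Matte Bon \cite{LM} use commutators to find subgroups of small support inside stabilizers, for actions already known not to be topologically free. Sections 4 and 5 use Enflo's inequality \cite{E}, Thurston's stability argument \cite{T}, and an iteration of displacement estimates in the manner of \cite{BMNR}.

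\medskip

We will use the following standard facts from \cite{CFP}. The group $F$ acts transitively on increasing $k$-tuples of dyadic rationals in $(0,1)$, for each $k$. Its commutator subgroup $F'$ consists of the elements that are trivial near $0$ and $1$. It is infinite and simple, and lies in every non-trivial normal subgroup of $F$. Each $F_I$ is identified with $F$ by a piecewise linear change of coordinate. In particular $F_I\leq[F_J,F_J]$ when $I$ lies in the interior of $J$.

\section{Commuting Conjugates in $\Bir(X)$}

We prove Theorem \ref{thm:bir} assuming Lemma \ref{lem:erase}, which is proved in the next section.

\medskip

{\bf Proof of Theorem \ref{thm:bir}.} Let $k$ be the ground field and $d=\dim X$. Fix $z\in[A,A]$ with $z\neq1$, and a finite generating set $E\ni1$ of $A$, of size $m$. Enlarging the generating set $S$ of $\Gamma$ only shortens words, so we assume that $S$ contains $z$ and $E\setminus\{1\}$. A \textit{letter} is an element of $S$ or the formal inverse of one.

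\medskip

We first find a prime power $q_0$ and a constant $C_0$ with the following property. For every large power $q$ of $q_0$ there is a non-empty finite set $\Omega$ on which the letters act by partially defined bijections, inverse letters acting by inverse maps, such that:

\medskip

(a-i) $|\Omega|\leq2q^d$, and each letter is undefined at no more than $C_0|\Omega|/q$ points;

\medskip

(a-ii) a word that is trivial in $\Gamma$ fixes every point at which it is defined;

\medskip

(a-iii) the letter $z$ has no fixed point.

\medskip

Here a word is defined at a point if its letters can be applied one after another.

\medskip

We may assume $X$ is affine. Represent each $s\in S$ by an isomorphism $U_s\to V_s$ between dense open subsets of $X$, choosing $U_z$ disjoint from the fixed locus of $z$. We spread these finitely many data out over a finitely generated subring $\mathcal{O}\subseteq k$. After inverting an element of $\mathcal{O}$, we obtain a flat affine $\mathcal{O}$-scheme $\mathcal{X}$ of finite type, with geometrically integral fibres of dimension $d$. We also obtain isomorphisms $\mathcal{U}_s\to\mathcal{V}_s$ between open subschemes that meet every fibre, and the one for $z$ has no fixed point.

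The scheme $\mathcal{X}$ is integral and separated. A word that is trivial in $\Gamma$ defines a morphism from an open subscheme of $\mathcal{X}$ to $\mathcal{X}$. This morphism agrees with the inclusion on the generic fibre, and hence everywhere.

Choose a maximal ideal of $\mathcal{O}$. Its residue field is a finite field $\mathbb{F}_{q_0}$. Let $\Omega$ be the set of $\mathbb{F}_q$-points of the corresponding fibre. Then (a-ii) and (a-iii) hold. By the Lang--Weil estimates \cite{LW}, we have $|\Omega|\sim q^d$, while a proper closed subset of the fibre has $O(q^{d-1})$ points. This gives (a-i).

\medskip

Now let $\kappa_1,\dots,\kappa_K$ be as in the statement, and put $\iota_i(a)=\kappa_ia\kappa_i^{-1}$. We represent each $\iota_i(z)$ by a word of length at most $2L+1$, and each $\gamma_\eps$ by a word of length at most $K(2L+1)$, in the obvious way. Choose $q$ large enough for the above, with
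$$4C_0K(2L+1)\leq q\leq C_1KL,$$
where $C_1$ is independent of $K$ and $L$. Since letters are injective, a word of length $l$ is undefined at no more than $C_0l|\Omega|/q$ points.

\medskip

For $y\in\Omega$, let $\Gamma_y$ be the set of elements of $\Gamma$ represented by some word that is defined at $y$ and fixes it. This is a subgroup. Call $y$ \textit{good} if the $K$ words $\kappa_iz\kappa_i^{-1}$ are all defined at $y$. At least three quarters of the points are good. By (a-iii), none of these words fixes a good point. By (a-ii), two words for the same element agree wherever both are defined. Hence
\begin{equation}\label{eq:good}
\iota_i(z)\notin\Gamma_y\qquad\text{for all $i$ and all good $y$.}
\end{equation}

For each $\eps$, the word $\gamma_\eps$ is defined and takes a good value at no fewer than half of the points of $\Omega$. So there is a point $x$ at which this happens for at least half of all $\eps\in E^K$. Therefore there are a good point $y$ and a set $D\subseteq E^K$ such that
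$$|D|\geq\frac{m^K}{2|\Omega|},\qquad \gamma_\eps x=y\ \text{ for all }\eps\in D.$$
Then $\gamma_{\eps'}\gamma_\eps^{-1}\in\Gamma_y$ for all $\eps,\eps'\in D$. If $|D|>2m^K(1-1/m)^{K/2}$, then Lemma \ref{lem:erase} with $\theta=1/2$ puts some $\iota_i(z)$ in $\Gamma_y$, contrary to \eqref{eq:good}. Thus
$$(1-1/m)^{-K/2}\leq4|\Omega|\leq8(C_1KL)^d.$$
Taking logarithms gives $K\leq C\log L$. $\square$

\medskip

Informally, the proof compares two rates of growth. The birational maps behave like permutations of a set whose size is polynomial in $KL$, while the commuting copies of $A$ need a set whose size is exponential in $K$.

\medskip

{\bf Proof of Theorem \ref{thm:main}(i).} Take a dyadic interval $I$ and $t\in F$ such that $t(I)$ lies to the right of $I$. The intervals $t^i(I)$ are pairwise disjoint, so $F_I$ commutes with $t^iF_It^{-i}$ for $i\geq1$. By Corollary \ref{cor:wreath}, the image of $F_I$ in $\Bir(X)$ is abelian. The kernel is thus non-trivial, and it contains $F'$. $\square$

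\section{Erasing Copies}

{\bf Proof of Lemma \ref{lem:erase}.} For $\eps\in D$, let $d_i(\eps)$ be the number of values taken by $\eps'_i$ as $\eps'$ ranges over the elements of $D$ that agree with $\eps$ in all coordinates before $i$. Choose an element of $D$ one coordinate at a time, each time uniformly among the values still possible. The probabilities of the outcomes add up to one, so
$$\sum_{\eps\in D}\ \prod_{i=1}^K\frac1{d_i(\eps)}=1.$$
If $d_i(\eps)<m$ for at least $\theta K$ indices, the term of $\eps$ is at least $m^{-K}(1-1/m)^{-\theta K}$. So there are at most $m^K(1-1/m)^{\theta K}$ such $\eps$. The same bound holds when the order of the coordinates is reversed.

\medskip

By the hypothesis on $|D|$, some $\eps\in D$ is exceptional for neither order. For this $\eps$, more than $(1-2\theta)K$ indices $i$ have both of the following properties:

\medskip

(b-i) for each $e\in E$, some $\eps'\in D$ has $\eps'_i=e$ and agrees with $\eps$ before $i$;

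\medskip

(b-ii) for each $e\in E$, some $\eps''\in D$ has $\eps''_i=e$ and agrees with $\eps$ after $i$.

\medskip

Fix such an $i$. Let $\Gamma_+$ and $\Gamma_-$ be the subgroups generated by the $\iota_j(A)$ with $j>i$ and with $j<i$, respectively. The three groups $\Gamma_+$, $\Gamma_-$ and $\iota_i(A)$ commute with one another. For each $e\in E$ we have elements
$$u_e=\gamma_{\eps'}\gamma_\eps^{-1}\in\iota_i(e\eps_i^{-1})\Gamma_+,\qquad v_e=\gamma_{\eps''}\gamma_\eps^{-1}\in\iota_i(e\eps_i^{-1})\Gamma_-.$$

The set $E\eps_i^{-1}$ generates $A$, because $1\in E$. Given $g,h\in A$, write them as words in this set. Substituting the $u_e$ in the first word and the $v_e$ in the second gives elements $U\in\iota_i(g)\Gamma_+$ and $V\in\iota_i(h)\Gamma_-$. Then
$$[U,V]=\iota_i([g,h]).$$
Every $z\in[A,A]$ is a product of commutators, so $\iota_i(z)$ is a word in the $u_e$ and $v_e$. The length of this word depends only on $z$ and $\eps_i$. We let $\ell(z)$ be its maximum over the $m$ possible values of $\eps_i$. $\square$

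\section{Almost Fixed Points}

On a manifold, the pigeonhole principle gives words that only nearly fix a point. To compose them we must control their expansion. The trivial bound on the expansion is exponential in $K$, at a rate too large to be of use. We will see that for most words the rate is as small as we wish.

\medskip

Let $N$ be a compact connected Riemannian manifold of dimension $n\geq1$, possibly with boundary, with distance $d$. We consider an action of $F$ on $N$ and a Borel probability measure $\nu$, in one of two cases:

\medskip

(c-i) the action is by $C^1$ diffeomorphisms, and $\nu$ is arbitrary;

\medskip

(c-ii) the action is by bi-Lipschitz homeomorphisms, and $\nu$ is the normalized volume, which is preserved.

\medskip

In case (c-ii), Rademacher's theorem gives an invariant set $N_0$ of full measure on which every element of $F$ is differentiable. In case (c-i) we put $N_0=N$.

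\medskip

Fix dyadic intervals $I_0,I_1,I_2,I_3$, each in the interior of the next, and put
$$P=F_{I_0},\qquad Q=F_{I_1},\qquad R=F_{I_2},\qquad A=F_{I_3}.$$
Each of $P,Q,R$ lies in the commutator subgroup of the next group. Choose $c\in A$ with $c(I_2)=I_0$, and a finite generating set $E$ of $A$ containing $1$ and $c$. Let $m=|E|$. Choose $t,\alpha_0,\alpha_1\in F$ such that $t(I_3)$ lies to the right of $I_3$, while $\alpha_0(I_3)$ and $\alpha_1(I_3)$ are disjoint subintervals of $I_3$. Fix a finite symmetric generating set of $F$ containing $E\cup\{t,\alpha_0,\alpha_1\}$, and a number $\Lambda$ such that each generator is $e^\Lambda$-Lipschitz on $N$.

\medskip

Given integers $b,J\geq1$, put $B=2^b$ and $K=JB$. Let $W$ be the set of the $B$ products of $b$ factors $\alpha_0$ or $\alpha_1$. Enumerate the elements $t^j\omega$, for $1\leq j\leq J$ and $\omega\in W$, as $\kappa_1,\dots,\kappa_K$. They have length at most $J+b$, and the intervals $\kappa_i(I_3)$ are pairwise disjoint. So we may define $\gamma_\eps$ using $\iota_i(a)=\kappa_ia\kappa_i^{-1}$.

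We split $\eps\in E^K$ into $J$ blocks $\eps^1,\dots,\eps^J\in E^W$. Then
\begin{equation}\label{eq:blocks}
\gamma_\eps=\prod_{j=1}^Jt^j\beta_{\eps^j}t^{-j},\qquad\text{where}\quad\beta_\sigma=\prod_{\omega\in W}\omega\sigma_\omega\omega^{-1}.
\end{equation}
In particular $\gamma_\eps$ has length at most $2J+(2b+1)K$.

\begin{prop}\label{prop:almost}
Let $Z\subset[A,A]$ be finite, $0<p\leq1$ and $0<\theta\leq1/2$. There are $a>0$ and integers $b,J_0$, independent of $\nu$ in case {\rm(c-i)}, such that the following holds for all $J\geq J_0$. Let $\mathcal{Y}\subseteq N\times E^K$ be a Borel set of measure at least $p$ for the product of $\nu$ and the uniform probability. Then there are $(x,\eps)\in\mathcal{Y}$ and more than $(1-2\theta)K$ indices $i$ such that the point $w=\kappa_i^{-1}\gamma_\eps x$ satisfies
$$d(zw,w)\leq e^{-aK}\qquad\text{for all }z\in Z.$$
\end{prop}

We need an estimate for a single block. For $g\in F$, $w\in N$ and $r>0$, put
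$$\lambda_r(g,w)=\log^+\sup_{0<d(w,w')<r}\frac{d(gw,gw')}{d(w,w')}.$$

\begin{lem}\label{lem:block}
Let $C_0=4\sqrt n\,\Lambda$. For each $b$ there is $r>0$ such that the average
$$\frac1{m^{2B}}\sum_{\sigma,\sigma'\in E^W}\lambda_r(\beta_{\sigma'}\beta_\sigma^{-1},\beta_\sigma w)$$
is at most $C_0b\sqrt B+1$. In case {\rm(c-i)} this holds for every $w$, and in case {\rm(c-ii)} it holds after integrating over $w$.
\end{lem}

{\bf Proof.} Fix $w\in N_0$, and let $\mathcal{H}$ be the space of inner products on $T_wN$. Define the distance between two of them as $(\sum_k\log^2s_k)^{1/2}$, where the $s_k$ are the singular values of the identity map from one to the other. This makes $\mathcal{H}$ a symmetric space of non-positive curvature.

Let $f(\sigma)\in\mathcal{H}$ be the pull-back of the Riemannian metric by $D\beta_\sigma(w)$. The numbers $s_k$ for $f(\sigma)$ and $f(\sigma')$ are the singular values of $D(\beta_{\sigma'}\beta_\sigma^{-1})$ at $\beta_\sigma w$. If $\sigma$ and $\sigma'$ differ in one coordinate, then $\beta_{\sigma'}\beta_\sigma^{-1}$ has length at most $2b+2\leq4b$. In that case $f(\sigma)$ and $f(\sigma')$ are at distance at most $C_0b$.

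\medskip

In $\mathcal{H}$, as in any CAT(0) space, the squares of the diagonals of a quadrilateral add up to at most the sum of the squares of its sides. Enflo \cite{E} showed that this property passes to cubes: for any map $\{0,1\}^B\to\mathcal{H}$, the sum of the squared lengths of the $2^{B-1}$ main diagonals is at most that of the $B2^{B-1}$ edges.

Take $\sigma,\sigma'$ uniformly and independently, and apply this to the cube whose vertices are obtained by choosing each coordinate from $\sigma$ or from $\sigma'$. The ends of a random main diagonal have the same joint law as $(\sigma,\sigma')$. So the mean square distance between $f(\sigma)$ and $f(\sigma')$ is at most $B(C_0b)^2$. Consequently the average of
$$\log^+\|D(\beta_{\sigma'}\beta_\sigma^{-1})(\beta_\sigma w)\|$$
is at most $C_0b\sqrt B$.

\medskip

For fixed $b$ only finitely many elements $g=\beta_{\sigma'}\beta_\sigma^{-1}$ occur. As $r\to0$, we have $\lambda_r(g,\cdot)\to\log^+\|Dg\|$. The convergence is uniform in case (c-i), and is bounded and almost everywhere in case (c-ii). The lemma follows. $\square$

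\bigskip

{\bf Proof of Proposition \ref{prop:almost}.} Let $\ell=\max_{z\in Z}\ell(z)$. Define $a$ and $\delta$ by
$$e^{-4an}=(1-1/m)^\theta,\qquad\delta=\frac a{2\ell+4}.$$
Choose $b$ so large that
\begin{equation}\label{eq:b}
2\Lambda+C_0b\sqrt B+1\leq p\delta B/4,
\end{equation}
and take $r$ from Lemma \ref{lem:block}.

\medskip

For $\Delta\geq1$, say that $g\in F$ is \textit{$\Delta$-tame at $y$} if $d(gy,gw)\leq\Delta\,d(y,w)$ whenever $d(y,w)<r/\Delta$. Every $g$ is $e^{\lambda_r(g,y)}$-tame at $y$. If $g$ is $\Delta$-tame at $y$ and $h$ is $\Delta'$-tame at $gy$, then $hg$ is $\Delta\Delta'$-tame at $y$.

\medskip

Choose $x$ with law $\nu$ and $\eps,\eps'\in E^K$ uniformly, all three independently. Put $g_j=\beta_{(\eps')^j}\beta_{\eps^j}^{-1}$. By \eqref{eq:blocks},
$$\gamma_{\eps'}\gamma_\eps^{-1}=t^J\,g_Jt^{-1}\,g_{J-1}t^{-1}\cdots g_1t^{-1}.$$
When this word is applied to $\gamma_\eps x$, the factor $g_j$ acts at the point $\beta_{\eps^j}w_j$, where
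$$w_j=t^{-j}\Big(\prod_{k<j}t^k\beta_{(\eps')^k}t^{-k}\Big)\Big(\prod_{k>j}t^k\beta_{\eps^k}t^{-k}\Big)x.$$
The point $w_j$ is independent of the $j$-th blocks of $\eps$ and $\eps'$, and in case (c-ii) its law is $\nu$. Thus $\gamma_{\eps'}\gamma_\eps^{-1}$ is $e^T$-tame at $\gamma_\eps x$, where
$$T=T(x,\eps,\eps')=2\Lambda J+\sum_{j=1}^J\lambda_r(g_j,\beta_{\eps^j}w_j).$$
By Lemma \ref{lem:block} and \eqref{eq:b}, the expectation of $T$ is at most $p\delta K/4$. So $T>\delta K$ with probability at most $p/4$.

\medskip

By Fubini's theorem, we can now fix $x$ and $\eps^*$ for which the set
$$G=\{\eps:\ (x,\eps)\in\mathcal{Y},\ \ T(x,\eps,\eps^*)\leq\delta K,\ \ T(x,\eps^*,\eps)\leq\delta K\}$$
has at least $pm^K/2$ elements. Put $\Delta=e^{2\delta K}$. Passing through $\gamma_{\eps^*}x$, we see that $\gamma_{\eps'}\gamma_\eps^{-1}$ is $\Delta$-tame at $\gamma_\eps x$ for all $\eps,\eps'\in G$.

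\medskip

Put $\eta=e^{-3aK}$. The manifold is covered by $O(e^{3anK})$ sets of diameter at most $\eta$. So, for large $J$, there is $D\subseteq G$ with
$$|D|>2m^Ke^{-4anK}=2m^K(1-1/m)^{\theta K}$$
such that the points $\gamma_\eps x$, $\eps\in D$, are within $\eta$ of one another. Take $\eps\in D$ from Lemma \ref{lem:erase}, and put $y=\gamma_\eps x$.

Let $u=\gamma_{\eps'}\gamma_\eps^{-1}$ with $\eps'\in D$. Then $d(uy,y)\leq\eta$, the element $u$ is $\Delta$-tame at $y$, and $u^{-1}$ is $\Delta$-tame at $uy$. Hence
$$d(u^{\pm1}w,y)\leq\Delta\,(d(w,y)+\eta)\qquad\text{whenever}\quad d(w,y)+\eta<r/\Delta.$$
For large $J$ we have $(2\Delta)^{\ell+1}\eta\leq2^{\ell+1}e^{-2aK}<r$. By induction, a product of $k\leq\ell$ such elements $u^{\pm1}$ moves $y$ by at most $(2\Delta)^k\eta$. So, for each index $i$ given by Lemma \ref{lem:erase} and each $z\in Z$,
$$d(\kappa_iz\kappa_i^{-1}y,y)\leq2^{\ell+1}e^{-2aK}.$$

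Finally, if $J\geq b$, then $\kappa_i^{-1}$ has Lipschitz constant at most $e^{2\Lambda J}\leq e^{\delta K}$, by \eqref{eq:b}. Since $\delta<a$, applying $\kappa_i^{-1}$ gives the required estimate for large $J$. $\square$

\section{Conservative and Analytic Actions}

We keep the notation of Section 4. When there is an invariant measure, Proposition \ref{prop:almost} is all we need. The next theorem contains Theorem \ref{thm:main}(iii), since the volume has full support.

\begin{thm}\label{thm:measure}
In either of the cases {\rm(c-i)} and {\rm(c-ii)}, suppose that $\nu$ is invariant under $F$. Then $F'$ fixes $\nu$-almost every point.
\end{thm}

{\bf Proof.} The elements that fix almost every point form a normal subgroup. So it suffices to show that every $z\in[A,A]$ is such an element. Otherwise, for some $s>0$, the set $Y=\{w:d(zw,w)>s\}$ has measure $2p>0$.

Apply Proposition \ref{prop:almost} with $Z=\{z\}$ and $\theta=p/2$. Let $\mathcal{Y}$ be the set of pairs $(x,\eps)$ such that $\kappa_i^{-1}\gamma_\eps x\in Y$ for at least $pK$ indices $i$. By invariance, the proportion of such indices has mean $2p$, so $\mathcal{Y}$ has measure at least $p$. The proposition gives $(x,\eps)\in\mathcal{Y}$ and more than $(1-p)K$ indices. One of them satisfies $\kappa_i^{-1}\gamma_\eps x\in Y$. Hence $s<e^{-aK}$, which is false for large $J$. $\square$

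\bigskip

Without an invariant measure, there is no obvious lower bound on the displacements. We obtain one by magnifying with the element $c$. From now on the action is $C^1$. For $H\in\{P,Q,R\}$, fix a finite symmetric generating set $S_H$ and put
$$\rho_H(x)=\max_{s\in S_H}d(sx,x).$$
For each $g\in H$ we have $d(gx,x)\leq C_g\,\rho_H(x)$, with $C_g$ independent of $x$. It follows that if $g\in F$ conjugates one of these groups $H$ onto another one $H_1$, then $\rho_H(x)$ and $\rho_{H_1}(gx)$ agree up to a bounded factor.

\begin{lem}\label{lem:flat}
For each $M\geq1$ there is $C_M$ such that $\rho_P\leq C_M\,\rho_R^M$ on $N$.
\end{lem}

{\bf Proof.} We first claim that for every $\eta>0$ there is $r>0$ such that
\begin{equation}\label{eq:thurston}
\rho_R(x)<r\quad\Longrightarrow\quad\rho_P(x)\leq\eta\,\rho_Q(x).
\end{equation}
If not, there are points $x_k\to x$ with $\rho_R(x_k)\to0$ and $\rho_P(x_k)>\eta\rho_Q(x_k)$. Note that $\rho_Q(x_k)>0$, since $P\leq Q$.

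The group $R$ fixes $x$. It is finitely generated and not residually finite, so by Malcev's theorem the derivative $R\to GL(T_xN)$ is not injective. Hence every element of $Q\leq[R,R]$ has derivative equal to the identity at $x$. Work in a chart at $x$. After passing to a subsequence, the limit
$$v(g)=\lim_{k\to\infty}\frac{gx_k-x_k}{\rho_Q(x_k)}\in\mathbb{R}^n$$
exists for all $g\in Q$. Since $g$ is $C^1$ and tangent to the identity at $x$, we have
$$ghx_k-gx_k=hx_k-x_k+o(|hx_k-x_k|)\qquad(g,h\in Q).$$
So $v$ is a homomorphism, and it vanishes on $P\leq[Q,Q]$. Thus $\rho_P(x_k)/\rho_Q(x_k)\to0$. This contradiction proves the claim.

\medskip

Choose $h\in R$ with $h(I_1)=I_0$. Then $hRh^{-1}=R$ and $hQh^{-1}=P$. So there is $C\geq2$ with $\rho_R(hx)\leq C\rho_R(x)$ and $\rho_Q(x)\leq C\rho_P(hx)$ for all $x$. By \eqref{eq:thurston} with $\eta=C^{-M-1}$,
$$\rho_R(x)<r\quad\Longrightarrow\quad\rho_P(x)\leq C^{-M}\rho_P(hx).$$
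Suppose $0<\rho_R(x)<r$, and let $k$ be the largest integer with $C^k\rho_R(x)<r$. The last inequality applies at $x,hx,\dots,h^kx$, and gives
$$\rho_P(x)\leq C^{-M(k+1)}\operatorname{diam}N\leq(\rho_R(x)/r)^M\operatorname{diam}N.$$
The resulting bound on $\rho_P(x)$ is trivial when $\rho_R(x)=0$ or $\rho_R(x)\geq r$. $\square$

\medskip

Since $cRc^{-1}=P$, the case $M=2$ gives a constant $c_0>0$ with
\begin{equation}\label{eq:magnify}
\rho_P(cx)\geq c_0\,\rho_P(x)^{1/2}\qquad\text{for all }x\in N.
\end{equation}

\medskip

{\bf Proof of Theorem \ref{thm:mult}.} Apply Proposition \ref{prop:almost} with $p=1$, $\theta=1/2$ and
$$Z=\{gsg^{-1}:g\in E,\ s\in S_R\}\subset[A,A].$$
This fixes $a$ and $b$. For $J\geq J_0$, consider the continuous function
$$\Phi(x)=\min_{1\leq i\leq K}\rho_P(\kappa_i^{-1}x).$$
We claim that $\Phi$ vanishes identically when $J$ is large. Suppose instead that its maximum is positive, and is attained at $x$.

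\medskip

For any $\eps$ and $i$ we can write $\kappa_i^{-1}\gamma_\eps=\eps_ih\kappa_i^{-1}$, where
$$h=\kappa_i^{-1}\Big(\prod_{j\neq i}\iota_j(\eps_j)\Big)\kappa_i.$$
The element $h$ commutes with $A$. By \eqref{eq:blocks}, its inverse is $e^{C_1K}$-Lipschitz, where $C_1$ does not depend on $J$. So
$$d(shw,hw)=d(hsw,hw)\geq e^{-C_1K}d(sw,w)$$
for all $s\in P$ and $w\in N$. Therefore
\begin{equation}\label{eq:lower}
\rho_P(\eps_i^{-1}\kappa_i^{-1}\gamma_\eps x)\geq e^{-C_1K}\Phi(x)\qquad\text{for all $\eps$ and $i$.}
\end{equation}

First take $\eps=(c,\dots,c)$, which magnifies all the copies at once. By \eqref{eq:magnify}, \eqref{eq:lower} and the choice of $x$,
$$\Phi(x)\geq\Phi(\gamma_\eps x)\geq c_0\,e^{-C_1K/2}\,\Phi(x)^{1/2}.$$
Thus $\Phi(x)\geq c_0^2e^{-C_1K}$.

\medskip

Next let $\nu$ be the Dirac mass at $x$, and let $\mathcal{Y}=\{x\}\times E^K$. Proposition \ref{prop:almost} gives $\eps$ and $i$ such that every element of $Z$ moves $w=\kappa_i^{-1}\gamma_\eps x$ by at most $e^{-aK}$. Since $\eps_iS_R\eps_i^{-1}\subseteq Z$, we get $\rho_R(\eps_i^{-1}w)\leq e^{\Lambda-aK}$. Now \eqref{eq:lower} and Lemma \ref{lem:flat} yield
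$$c_0^2\,e^{-2C_1K}\leq\rho_P(\eps_i^{-1}w)\leq C_M\,e^{M(\Lambda-aK)}.$$
Fix $M\geq1$ with $Ma>2C_1$. The inequality is then false for large $J$, and the claim follows.

\medskip

So, for a suitable $K$, each point of $N$ is fixed by one of the groups $\kappa_iP\kappa_i^{-1}=F_{\kappa_i(I_0)}$. Any $K$ pairwise disjoint dyadic intervals are the images of the intervals $\kappa_i(I_0)$, in some order, under a single element of $F$. Conjugating by this element finishes the proof. $\square$

\bigskip

{\bf Proof of Theorem \ref{thm:main}(ii).} By Theorem \ref{thm:mult}, the manifold $N$ is the union of finitely many closed sets, each the fixed set of some $F_I$. One of these sets has non-empty interior. The action is analytic and $N$ is connected, so the corresponding group $F_I$ acts trivially. The kernel of the action is thus non-trivial, and it contains $F'$. $\square$

\end{document}
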